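\documentclass[12pt,a4paper,twoside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,enumerate,a4wide,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}

\newcommand{\ddbar}{\partial\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\HoLk}{H^0(L^k)}
\newcommand{\Fcal}{\mathcal F}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Mcal}{\mathcal M}
\newcommand{\Hcal}{\mathcal H}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\Tcal}{\mathcal T}
\newcommand{\Cbb}{\mathbb C}
\newcommand{\Ebb}{\mathbb E}
\newcommand{\Nbb}{\mathbb N}
\newcommand{\Var}{\operatorname{Var}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Second order equidistribution of Fekete points]{Second order equidistribution of Fekete points on complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
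We find the second term in the equidistribution of Fekete points for the powers
$L^k$ of a positive line bundle over a compact complex manifold of any
dimension. It has order $1/k$ and is given by the scalar curvature, so the
Fekete points converge faster than $1/k$ exactly when the scalar curvature is
constant. In dimension at least two this yields the asymptotics, in quadratic
mean, of their discrepancy in balls. The method also applies to the associated
$\beta$-ensembles. For every $\beta>0$ and in every dimension we prove a strong
Szeg\H o theorem and, for almost every reference volume form, a central limit
theorem along a set of powers of density one. The main tool is the convexity of
the norm of the Vandermonde determinant along geodesics in the space of K\"ahler
metrics.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{}
Let $X$ be a compact connected complex manifold of dimension $n$, and let $L$ be
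a holomorphic line bundle over $X$ with a smooth hermitian metric $\phi$ of
positive curvature. Write $N=N_k$ for the dimension of the space $\HoLk$ of
holomorphic sections of $L^k$. Choose a basis $s_1,\dots,s_N$ of this space and
form the Vandermonde determinant
\[
D(x_1,\dots,x_N)=\det\big(s_i(x_j)\big).
\]
The metric $k\phi$ gives it a pointwise norm $|D|_\phi$ on $X^N$, and the points
of $X^N$ where this norm is largest are the \emph{Fekete configurations}. Another
basis changes $D$ only by a constant factor. For the hyperplane bundle over
$\mathbb{CP}^n$ they are the extremal nodes for weighted interpolation by
polynomials of degree $k$ in $n$ variables.

Let $\Fcal_k$ be any Fekete configuration for $L^k$, and set
\[
\mu_k=\frac1N\sum_{x\in\Fcal_k}\delta_x,\qquad
\nu=\frac{(i\ddbar\phi)^n}{\int_X(i\ddbar\phi)^n}.
\]
By a theorem of Berman, Boucksom and Witt Nystr\"om \cite{BBW11}, which holds in
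much greater generality, $\mu_k$ converges weakly to $\nu$. Lev and
Ortega-Cerd\`a \cite{LO16} proved that the error is $O(k^{-1/2})$ on balls and on
Lipschitz functions, and that for Lipschitz functions this order cannot be
improved. Rates of convergence under weaker hypotheses on the data were obtained
in \cite{DMN17}, and on Riemann surfaces in \cite{Wu26}.

The lower bound $k^{-1/2}$ holds for any $N$ points, and only reflects the
discreteness of $\mu_k$. It leaves open how far the density of the Fekete points
really is from $\nu$. Our main result answers this question. In local coordinates
let $\phi_{a\bar b}=\partial^2\phi/\partial z_a\partial\bar z_b$, let
$\phi^{a\bar b}$ be the inverse matrix, and put
\[
\Delta f=\sum\phi^{a\bar b}f_{a\bar b},\qquad
|\partial f|^2=\sum\phi^{a\bar b}f_af_{\bar b},\qquad
S=-\Delta\log\det(\phi_{a\bar b}).
\]
Thus $S$ is the \emph{scalar curvature} of the K\"ahler form $i\ddbar\phi$. Its
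mean value with respect to $\nu$ is denoted by $\bar S$.

\begin{thm}\label{thm_main}
There is $\kappa>0$, depending only on $n$, such that for every smooth function
$f$ on $X$
\begin{equation}\label{eq_main}
\int_X f\,d\mu_k=\int_X f\,d\nu+\frac1{2k}\int_X f\,(S-\bar S)\,d\nu+O(k^{-1-\kappa}),
\end{equation}
uniformly over all Fekete configurations.
\end{thm}

The first two terms on the right are those of the Tian--Yau--Zelditch expansion
of the Bergman function \cite{Zel98,Lu00}. The theorem gives a characterization
of the canonical metrics of K\"ahler geometry by an extremal problem for points.

\begin{corollary}
The form $i\ddbar\phi$ has constant scalar curvature if and only if
$\int f\,d\mu_k=\int f\,d\nu+o(1/k)$ for every smooth $f$.
\end{corollary}

In dimension one $-\log|D|$ is essentially the energy of a Coulomb gas, and the
counterpart of Theorem~\ref{thm_main} for weighted Fekete points in the plane is
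due to Lebl\'e and Serfaty \cite{LS18}. For $n\ge2$ the determinant is not a
product over pairs of points, and their methods are not available.

Two derivatives of the test function are enough to see the second term.

\begin{thm}\label{thm_C2}
We have
\[
\frac1k\lesssim\sup_{\|f\|_{C^2}\le1}\Big|\int_X f\,d\mu_k-\int_X f\,d\nu\Big|\lesssim\frac1k,
\]
and \eqref{eq_main} holds for every $f\in C^2(X)$ with the error term $o(1/k)$.
\end{thm}

We can also count points in balls. Fix a Riemannian metric on $X$, and let
$B(x,r)$ denote its geodesic balls.

\begin{thm}\label{thm_balls}
Let $r>0$ be smaller than the injectivity radius. If $n\ge2$ then
\[
k\,\Big(\frac{\#(\Fcal_k\cap B(x,r))}{\#\Fcal_k}-\nu(B(x,r))\Big)
\longrightarrow\frac12\int_{B(x,r)}(S-\bar S)\,d\nu
\]
in $L^2(X)$, as functions of the center $x$. If $n=1$ then the $L^2(X)$ norm of
the expression in parentheses is $O(k^{-3/4})$.
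\end{thm}

So for $n\ge2$ the discrepancy in a typical ball is $O(1/k)$, the square of the
bound in \cite{LO16}. For $n=1$ the exponent $3/4$ is the one in Beck's lower
bound for spherical caps \cite{Bec84}; see \cite{MM21,BMO26} for related results
on the sphere. We do not improve the bound $k^{-1/2}$ for the worst ball.

\subsection{}
Fekete configurations are the ground states of a family of random point
processes. Given $0<\beta<\infty$ and a smooth volume form $dV$ on $X$, the
\emph{$\beta$-ensemble} is the probability measure on $X^N$ proportional to
\[
|D(x_1,\dots,x_N)|_\phi^{\beta}\,dV(x_1)\cdots dV(x_N).
\]
Its leading order behavior is known for all $\beta$, see
\cite{Ber14,CMMO18,DN18}. For $\beta=2$ the process is determinantal, and Berman
\cite{Ber18} showed that its fluctuations are described by the Gaussian free
field. For other values of $\beta$ this was proved for the planar Coulomb gas by
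Lebl\'e and Serfaty \cite{LS18} and by Bauerschmidt, Bourgade, Nikula and Yau
\cite{BBNY19}. We are not aware of a published result on the limiting
fluctuations when $n\ge2$ and $\beta\ne2$.

For a smooth real function $f$ define
\begin{equation}\label{eq_m}
m(f)=\frac12\int_X f\,(S-\bar S)\,d\nu+\frac2\beta\int_X\Delta f\,\log\frac{d\nu}{dV}\,d\nu,
\qquad
\sigma^2(f)=\frac2\beta\int_X|\partial f|^2\,d\nu.
\end{equation}
The following is a strong Szeg\H o theorem for all $\beta$ and all $n$.

\begin{thm}\label{thm_szego}
Let $0<\beta<\infty$. There is $\kappa=\kappa(n,\beta)>0$ such that for every
smooth real $f$
\[
\log\Ebb\,\exp\Big(\sum_{j=1}^Nf(x_j)\Big)
=N\int_X f\,d\nu+\frac Nk\Big(m(f)+\frac{\sigma^2(f)}2+O(k^{-\kappa})\Big).
\]
\end{thm}

When $n=1$ the ratio $N/k$ has a positive limit, and this is the central limit
theorem on a compact Riemann surface. When $n\ge2$ it shows that
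$k\big(N^{-1}\sum f(x_j)-\int f\,d\nu\big)$ tends to $m(f)$ in probability, and
satisfies a large deviation principle with speed $N/k$ and quadratic rate. The
central limit theorem then concerns a finer scale. It holds after a generic
change of the volume form, with no change of the metric $\phi$.

\begin{thm}\label{thm_clt}
Let $0<\beta<\infty$, and let $f_1,f_2,\dots$ be smooth real functions such that
$\sum_i\|f_i\|_{C^l}<\infty$ for every $l$. For Lebesgue almost every
$a\in[-1,1]^\Nbb$ there is a set $K\subset\Nbb$ of density one with the following
property. In the $\beta$-ensemble with the volume form $e^{\sum a_if_i}\,dV$, for
every $f$ in the linear span of the $f_i$, the random variables
\[
Y_k(f)=\sqrt{\frac kN}\,\Big(\sum_{j=1}^Nf(x_j)-\Ebb\sum_{j=1}^Nf(x_j)\Big)
\]
converge in law, as $k\to\infty$ in $K$, to a centered Gaussian variable with
variance $\sigma^2(f)$.
\end{thm}

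The $f_i$ may be taken arbitrarily small, with span dense in $C^\infty(X)$. We do
not know whether the exceptional volume forms and the exceptional values of $k$
can occur. For comparison, the central limit theorem of \cite{Ser23} for the
Coulomb gas in $\mathbb R^3$ assumes the absence of a phase transition.

\subsection{}
As in \cite{BBW11,Joh98,LS18}, we obtain the distribution of the points by
differentiating the logarithm of a norm of $D$ with respect to the metric. By
cutting a configuration into small cubes and moving them from one metric to
another, we show that the dependence of this logarithm on the metric is
described, up to $o(N)$, by the energy functionals of Aubin and Mabuchi. In
dimension one, expansions to order $N$ go back to \cite{SS15,LS18}, and the role
of the Mabuchi energy was predicted in \cite{ZW06,FK14}.

Such an expansion is not enough. Combined with the usual convexity in $\phi$, it
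determines $\int f\,d\mu_k$ only up to $o(k^{-1/2})$, because the leading term
has a second derivative of order $kN$. We therefore move the metric along a
geodesic in the sense of Mabuchi, Semmes and Donaldson \cite{Sem92,Don99}. The
leading term is then affine. At the same time the points can be carried along
holomorphic discs, on which $\log|D|$ is subharmonic, so convexity is retained at
the scale $N$ and the second term can be differentiated. This step is inspired by
the convexity of Hilbert norms along geodesics \cite{Bern09,BB17}. It also gives
a sharp lower bound for the variance, which is the source of
Theorem~\ref{thm_clt}.

\subsection{}
The paper is organized as follows. Section~\ref{sec_prelim} collects the known
facts that we use. Section~\ref{sec_gram} studies the Gram matrix of a
configuration, and Section~\ref{sec_compare} compares the determinants for two
metrics. Section~\ref{sec_convex} contains the convexity argument and the proof
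of Theorem~\ref{thm_main}. Theorems~\ref{thm_C2} and~\ref{thm_balls} are proved
in Section~\ref{sec_fekete}, and Theorems~\ref{thm_szego} and~\ref{thm_clt} in
Section~\ref{sec_fluct}.

\section{Preliminaries}\label{sec_prelim}

Here we fix the notation and state the results on the Bergman kernel that will be
needed.

\subsection{Metrics}
A metric $\psi$ on $L$ is represented in each local frame by a smooth weight,
also denoted by $\psi$. A section of $L^k$ represented by a function $F$ has norm
$|s|_\psi^2=|F|^2e^{-k\psi}$. The difference of two metrics is a function on $X$.
If $\psi$ is positive, then $\nu_\psi$, $\Delta_\psi$, $|\partial f|_\psi$,
$S_\psi$ and $m_\psi$ are defined as in the introduction, with $\psi$ in place of
$\phi$. The numbers $\bar S$ and $\int_X(i\ddbar\psi)^n$ do not depend on $\psi$.

A family of positive metrics is called \emph{bounded} if the functions
$\psi-\phi$ form a bounded subset of $C^\infty(X)$ and
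$i\ddbar\psi\ge c\,i\ddbar\phi$ for a fixed $c>0$. All metrics below belong to a
bounded family. The constants $c$, $C$ and those implicit in $\lesssim$ and
$O(\cdot)$ may depend on this family, on $\beta$ and on $dV$, but not on $k$. We
always assume that $k$ is sufficiently large. Test functions are real, and $d$ is
the distance of the fixed Riemannian metric.

We allow $\beta=\infty$, which corresponds to Fekete points, and write
\[
p=\frac\beta2,\qquad q=\min(p,1),\qquad \kappa=\frac{q}{48n+88}.
\]
For any measure, $\|\cdot\|_{L^p}^q$ is subadditive.

\subsection{Bergman kernel}
We give $\HoLk$ the norm $\|s\|^2=\int|s|_\psi^2\,d\nu_\psi$, and denote its
reproducing kernel by $\Pi(x,y)$. We have $N\asymp k^n$, and
\begin{align}
|\Pi(x,x)|&=N\Big(1+\frac{S_\psi(x)-\bar S}{2k}+O(k^{-2})\Big),\label{eq_diag}\\
|\Pi(x,y)|&\lesssim N\exp\big(-c\sqrt k\,d(x,y)\big).\label{eq_off}
\end{align}
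Near any point one can choose coordinates $z$ and a frame in which
$\psi(z)=|z|^2+O(|z|^3)$. We call them \emph{normalized}. In normalized
coordinates, for $\rho=|z|+|z'|\le k^{-1/3}$ and every fixed $A$,
\begin{equation}\label{eq_near}
\frac{\Pi(z,z')}{N}\,e^{-k(\psi(z)+\psi(z'))/2}
=P(\sqrt k\,z,\sqrt k\,z')\big(1+O(k\rho^3+k^{-1/2})\big)+O(k^{-A}),
\end{equation}
where $P(\zeta,\zeta')=\exp(\zeta\cdot\bar\zeta'-|\zeta|^2/2-|\zeta'|^2/2)$ is
the normalized Bargmann--Fock kernel. See \cite{Zel98,Lu00} for \eqref{eq_diag}
and \cite{Bern03,MaM15} for \eqref{eq_off}. The estimate \eqref{eq_near} is the
expansion in \cite{BBS08}, with Taylor's formula applied to its phase and
amplitude. All three estimates are uniform in bounded families, see
\cite[Chapter~4]{MaM07}.

\subsection{Energy functionals}
The Aubin--Mabuchi energy $\Ecal$ and the Mabuchi energy $\Mcal$ \cite{Mab86} are
the functionals on positive metrics which vanish at $\phi$ and satisfy
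\[
\frac d{dt}\Ecal(\psi_t)=\int_X\dot\psi_t\,d\nu_{\psi_t},\qquad
\frac d{dt}\Mcal(\psi_t)=-\int_X\dot\psi_t\,(S_{\psi_t}-\bar S)\,d\nu_{\psi_t}
\]
along smooth paths. Since
$\frac d{dt}\nu_{\psi_t}=(\Delta_{\psi_t}\dot\psi_t)\,\nu_{\psi_t}$, we have
\begin{equation}\label{eq_E2}
\frac{d^2}{dt^2}\Ecal(\psi_t)=\int_X c_t\,d\nu_{\psi_t},\qquad
c_t:=\ddot\psi_t-|\partial\dot\psi_t|^2_{\psi_t}.
\end{equation}
The path is a geodesic if $c_t=0$. We also need the entropy
$\Hcal(\psi)=\int\log(d\nu_\psi/dV)\,d\nu_\psi$, and Donaldson's functional
\cite{Don05}
\[
\Lcal_k(\psi)=\log\det\Big(\int_X\langle s_i,s_j\rangle_\psi\,d\nu_\psi\Big).
\]
The derivative of $\Lcal_k$ in the direction $f$ is
$\int(\Delta_\psi f-kf)\,|\Pi(x,x)|\,d\nu_\psi$. Inserting \eqref{eq_diag} and
integrating along the segment from $\phi$ to $\psi$ gives
\begin{equation}\label{eq_L}
\frac1N\big(\Lcal_k(\psi)-\Lcal_k(\phi)\big)=-k\,\Ecal(\psi)+\frac12\Mcal(\psi)+O(k^{-1}).
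\end{equation}

The two functionals at the center of the proof are
\[
\Psi_k(\psi)=\frac1N\log\big\|\,|D|_\psi^2\,\big\|_{L^p(dV^N)}+k\,\Ecal(\psi),
\qquad
\Psi(\psi)=\frac12\Mcal(\psi)-\frac1p\Hcal(\psi).
\]
By \eqref{eq_m}, the derivative of $\Psi$ at $\psi$ in the direction $f$ is
$-m_\psi(f)$.

\section{Gram matrices and their properties}\label{sec_gram}

In this section $\psi$ is fixed. We show that a small shift of the Gram matrix
has little effect on the norm of its determinant, and that configurations with a
large determinant are well spread.

\subsection{}
Let $J\subset\{1,\dots,N\}$ and let $(x_j)_{j\in J}$ be points of $X$. Choose a
unit vector $e_j$ in the fiber of $L^k$ at $x_j$, and let $A_J$ be the evaluation
map $s\mapsto(\langle s(x_j),e_j\rangle)_{j\in J}$. The \emph{Gram matrix} is
\[
G_J=N^{-1}A_JA_J^*.
\]
It is positive semidefinite, and its entries have modulus $|\Pi(x_i,x_j)|/N$. A
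different choice of the $e_j$ conjugates it by a diagonal unitary matrix. For
$J=\{1,\dots,N\}$ we simply write $G$. Then
\begin{equation}\label{eq_detG}
\det G=N^{-N}e^{-\Lcal_k(\psi)}\,|D|_\psi^2.
\end{equation}
We use Fischer's inequality, $\det G_{I\cup J}\le\det G_I\,\det G_J$ for disjoint
$I,J$. By \eqref{eq_diag} the diagonal entries are at most $2$, so that
\begin{equation}\label{eq_hadamard}
\det G\le2^{N-|J|}\det G_J\le2^N.
\end{equation}
Let $\|\cdot\|_p$ denote the norm in $L^p$ with respect to the product of copies
of $\nu_\psi$, and put
\[
Z(\psi)=\|\det G\|_p.
\]

\begin{lemma}\label{lem_complete}
We have $Z(\psi)^q\ge(2e)^{-N}$. Moreover, for every $J$ and $\delta>0$,
\[
\big\|\det(G_J+\delta)\big\|_p^q\le(2N)^{N-|J|}\exp\big(3N\delta^{q/2}\big)\,Z(\psi)^q.
\]
\end{lemma}

\begin{proof}
Let $|I|=N-l$ with $l\ge1$, and suppose that $\det G_I\ne0$. The sections
vanishing at the points $x_i$, $i\in I$, form a space of dimension $l$. Take an
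orthonormal basis $\sigma_1,\dots,\sigma_l$ of this space and put
$b=N^{-1}\sum|\sigma_a|^2$. By the Gram--Schmidt process,
\[
\det G_{I\cup\{j\}}=b(x_j)\det G_I,\qquad j\notin I.
\]
Since $0\le b\le2$ and $\int b\,d\nu_\psi=l/N$, we have $\|b\|_p^q\ge l/(2N)$,
both for $p\ge1$ and for $p<1$. Adding the missing points one at a time, we get
\[
\|\det G_I\|_p^q\le\frac{(2N)^l}{l!}\,Z(\psi)^q.
\]
The case $I=\emptyset$ gives the first assertion.

For the second we expand
$\det(G_J+\delta)=\sum_{I\subset J}\delta^{|J\setminus I|}\det G_I$. There are at
most $N^i/i!$ sets $I$ with $|J\setminus I|=i$. Hence
\[
\big\|\det(G_J+\delta)\big\|_p^q
\le(2N)^{N-|J|}Z(\psi)^q\sum_{i\ge0}\frac{(2N^2\delta^q)^i}{(i!)^2},
\]
and it remains to use $\sum t^i/(i!)^2\le e^{2\sqrt t}$.
\end{proof}

\subsection{}
Consider the set
\[
\Tcal=\{x\in X^N:\det G\ge e^{-C_0N}\}.
\]
The measures $dV$ and $\nu_\psi$ are comparable. So by Lemma~\ref{lem_complete}
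we can fix $C_0$ so large that, if $p<\infty$, the set $\Tcal$ carries at least
half of the integral of $(\det G)^p$, both for $\nu_\psi^N$ and for $dV^N$. If
$p=\infty$ we fix $C_0$ so that $\Tcal$ contains the Fekete configurations of
$\psi$.

\begin{lemma}\label{lem_rough}
If $x\in\Tcal$ then, uniformly for $g$ in a bounded subset of $C^\infty(X)$,
\[
\frac1N\sum_{j=1}^Ng(x_j)=\int_X g\,d\nu_\psi+O(k^{-1/2}).
\]
\end{lemma}

\begin{proof}
Let $t=\pm k^{-1/2}$ and let $G'$ be the Gram matrix for $\psi+tg$. By
\eqref{eq_detG}, \eqref{eq_L} and \eqref{eq_E2},
\[
\frac1N\log\frac{\det G'}{\det G}
=-kt\Big(\frac1N\sum_jg(x_j)-\int_X g\,d\nu_\psi\Big)+O(1).
\]
By \eqref{eq_hadamard} the left hand side is at most $C_0+\log2$, for both signs
of $t$.
\end{proof}

We also need to control the points at a small scale. From now on
\[
w=k^{1/(24n+44)}.
\]

\begin{lemma}\label{lem_crowd}
For every $x\in\Tcal$ there is a set of indices $I$ with $N-|I|\lesssim N/w^2$
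such that, for every $E\subset X$,
\[
\#\{j\in I:x_j\in E\}\lesssim N\,\nu_\psi(E'),
\]
where $E'$ is the set of points within distance $w/\sqrt k$ of $E$.
\end{lemma}

\begin{proof}
Partition $X$ into cells of diameter at most $w/\sqrt k$ and of measure
$\gtrsim w^{2n}/N$. Suppose that the points $x_j$, $j\in J$, lie in one cell, and
put $l=|J|$. Take normalized coordinates centered in this cell. The cell is
contained in a ball $|z|\le Cw/\sqrt k$, and $|k\psi|\lesssim w^2$ on the
concentric ball which is $e$ times larger. If a section $s$ vanishes to order $h$
at the origin, the Schwarz lemma and \eqref{eq_diag} give
\[
|s(x_j)|^2\le e^{Cw^2-2h}\sup_X|s|^2\le2Ne^{Cw^2-2h}\|s\|^2.
\]
These sections form a subspace of codimension at most $h^n$. Now
$2l\le2N\le e^{w^2}$. So for a suitable integer $h\asymp w^2$, the min-max
principle shows that all but $h^n$ of the eigenvalues of $G_J$ are at most
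$e^{-4w^2}$. The others are bounded by the trace, hence by $e^{w^2}$. If
$l\ge2h^n$ it follows that
\[
\det G_J\le e^{-w^2l}.
\]

Let $I$ consist of the indices of the points which lie in cells containing fewer
than $2h^n$ points. By Fischer's inequality,
\[
e^{-C_0N}\le\det G\le2^Ne^{-w^2(N-|I|)},
\]
so $N-|I|\lesssim N/w^2$. The cells meeting $E$ are contained in $E'$, so their
number is $\lesssim N\nu_\psi(E')/w^{2n}$. Each of them contains
$\lesssim w^{2n}$ points with index in $I$.
\end{proof}

\section{Comparison of two metrics}\label{sec_compare}

The goal of this section is the following expansion.

\begin{proposition}\label{prop_expansion}
Uniformly for $\psi$ in a bounded family,
\[
\Psi_k(\psi)-\Psi_k(\phi)=\Psi(\psi)-\Psi(\phi)+O(k^{-2\kappa}).
\]
\end{proposition}

The main point is that $Z(\psi)$ is almost independent of $\psi$. The reason is
that all positive metrics look alike at the scale $k^{-1/2}$, and have the same
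total volume.

\subsection{}
Let $R=w^3$, and let $Q\subset\Cbb^n$ be the cube of side $R$ centered at the
origin. We denote Lebesgue measure by $d\zeta$ or $dz$, and put
$v=2^nn!/\int_X(i\ddbar\phi)^n$. In local coordinates,
$d\nu_\psi=v\det(\psi_{a\bar b})\,dz$.

\begin{lemma}\label{lem_cubes}
There is an integer $M$, the same for all $\psi$ in a bounded family, and for each
$\psi$ there are embeddings $\tau_1,\dots,\tau_M\colon Q\to X$, such that:
\begin{enumerate}[\rm(i)]
\item each $\tau_i$ multiplies distances by a factor $\asymp k^{-1/2}$, and
$\tau_i^*\nu_\psi=(1+O(k^{-1/4}))\,vk^{-n}\,d\zeta$;
\item the sets $Q_i=\tau_i(Q)$ are at mutual distance $\gtrsim w/\sqrt k$, and
the complement of their union has measure $\lesssim w^{-2}$;
\item for a suitable choice of unit vectors in the fibers over $Q_i$, the entry
of the Gram matrix at the points $\tau_i(\zeta),\tau_i(\zeta')$ equals
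$P(\zeta,\zeta')+O(R^2k^{-1/4})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a smooth triangulation of $X$ in which each closed simplex lies in a chart.
In each of these charts take a cubic grid of mesh $k^{-1/4}$, and call a cube of
the grid a \emph{block} if it lies in the interior of the corresponding simplex.
The blocks cover $X$ up to measure $O(k^{-1/4})$.

In each block make a linear change of coordinates so that $(\psi_{a\bar b})$ is
the identity at the center. It is then $\operatorname{Id}+O(k^{-1/4})$ throughout
the block. In the new coordinates take a grid of mesh $(R+w)/\sqrt k$, keep the
cubes contained in the block, and replace each of them by the concentric cube of
side $R/\sqrt k$. Parametrize the resulting cubes by $Q$, using a translation and
a dilation. Then (i) holds, and the cubes are separated as required in (ii). The
measure left uncovered is
\[
O(k^{-1/4}+Rk^{-1/4}+w/R)=O(w^{-2}).
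\]
By (i), the number of cubes is therefore at least
$M=\lfloor(1-Cw^{-2})k^n/(vR^{2n})\rfloor$. We keep exactly $M$ of them, and (ii)
follows.

To get normalized coordinates at the center of $Q_i$ we need a further linear
change of the form $\operatorname{Id}+O(k^{-1/4})$, and a choice of frame. The
linear change alters the exponent in $P$ by $O(R^2k^{-1/4})$. The error in
\eqref{eq_near} is $O(R^3k^{-1/2})$, which is smaller. Since $|P|\le1$, this
proves (iii).
\end{proof}

\subsection{}
We now move configurations from one metric to another.

\begin{lemma}\label{lem_compare}
If $\psi$ and $\psi'$ belong to a bounded family then
\[
|\log Z(\psi)-\log Z(\psi')|\lesssim Nk^{-2\kappa}.
\]
\end{lemma}

\begin{proof}
We mark with a prime the objects associated with $\psi'$. Let
$\Omega=\bigcup Q_i$, and define $\Theta\colon\Omega\to X$ by
$\Theta=\tau_i'\circ\tau_i^{-1}$ on $Q_i$. This map is injective, and by
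Lemma~\ref{lem_cubes}(i),
\begin{equation}\label{eq_jac}
\Theta_*(\nu_\psi|_\Omega)\le(1+Ck^{-1/4})\,\nu_{\psi'}.
\end{equation}

Let $x\in\Tcal$, let $I$ be given by Lemma~\ref{lem_crowd}, and put
$J=\{j\in I:x_j\in\Omega\}$. A point within distance $w/\sqrt k$ of
$X\setminus\Omega$ either lies in $X\setminus\Omega$, or lies in some $Q_i$ within
this distance of its boundary. These points form a set of measure
$\lesssim w^{-2}+w/R$. Applying Lemma~\ref{lem_crowd} to $X\setminus\Omega$ and
to $Q_i$, we find that
\[
N-|J|\le\eta N,\quad\eta=Cw^{-2},\qquad\text{and}\qquad
\#\{j\in J:x_j\in Q_i\}\lesssim R^{2n}.
\]

Compare $G_J$ at the points $x_j$ with $G_J'$ at the points $\Theta(x_j)$. Group
the indices according to the cube which contains $x_j$. By
Lemma~\ref{lem_cubes}(iii), corresponding diagonal blocks of the two matrices
differ in operator norm by
\[
O(R^{2n+2}k^{-1/4})=O(w^{-5}).
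\]
All the other entries of both matrices are $O(e^{-cw})$, by \eqref{eq_off} and
Lemma~\ref{lem_cubes}(ii), so they contribute $O(Ne^{-cw})$. Thus
$G_J\le G_J'+\delta$ with $\delta=w^{-4}$, and by \eqref{eq_hadamard},
\[
\det G(x)\le2^{\eta N}\det\big(G_J'(\Theta x)+\delta\big).
\]

The set $J$ depends on $x$, but there are at most $(N+1)^{\eta N}$ possibilities
for it. We sum over all of them and take $L^p$ norms. Using the choice of $\Tcal$,
then \eqref{eq_jac}, and then Lemma~\ref{lem_complete} for $\psi'$, we obtain
\[
Z(\psi)^q\le2\,\big(4N(N+1)\big)^{\eta N}(1+Ck^{-1/4})^N\exp\big(3N\delta^{q/2}\big)\,Z(\psi')^q.
\]
Hence $\log Z(\psi)-\log Z(\psi')\lesssim Nw^{-q}=Nk^{-2\kappa}$. The roles of
$\psi$ and $\psi'$ can be exchanged.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_expansion}]
Let $p<\infty$ and $g=\log(d\nu_\psi/dV)$. Then
$dV^N=e^{-\sum g(x_j)}\,d\nu_\psi^N$. On $\Tcal$ the exponent equals
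$-N\Hcal(\psi)+O(Nk^{-1/2})$, by Lemma~\ref{lem_rough}. Since $\Tcal$ carries at
least half of both integrals,
\[
\frac1N\log\|\det G\|_{L^p(dV^N)}=\frac1N\log Z(\psi)-\frac1p\Hcal(\psi)+O(k^{-1/2}).
\]
For $p=\infty$ this is trivially true. By \eqref{eq_detG} it follows that
\[
\Psi_k(\psi)=\log N+\frac1N\Lcal_k(\psi)+k\,\Ecal(\psi)
+\frac1N\log Z(\psi)-\frac1p\Hcal(\psi)+O(k^{-1/2}).
\]
Now apply \eqref{eq_L} and Lemma~\ref{lem_compare}.
\end{proof}

\section{Convexity along geodesics}\label{sec_convex}

In this section we show that the expansion of Proposition~\ref{prop_expansion}
can be differentiated, and deduce Theorem~\ref{thm_main}.

\subsection{}
We need a substitute for the exponential map which is holomorphic on each tangent
space. Since $L$ is positive, $X$ embeds in a projective space. For $x\in X$, the
complement of the hyperplane orthogonal to $x$ is an affine chart, canonically
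identified with the tangent space of the projective space at $x$. The orthogonal
projection of this chart onto $T_xX$ is biholomorphic from a neighborhood of $x$
in $X$ to a neighborhood of $0$. Denote its inverse by $\operatorname{ex}_x$. By
compactness, $\operatorname{ex}_x(\xi)$ is defined for all $\xi\in T_xX$ of
length less than a fixed constant. It is smooth in $(x,\xi)$ and holomorphic in
$\xi$, and its differential at $\xi=0$ is the identity.

\begin{lemma}\label{lem_convex}
Let $\psi_t$ be a smooth path in a bounded family of metrics, and let $c_t$ be as
in \eqref{eq_E2}. Then, in the sense of distributions,
\[
\frac{d^2}{dt^2}\Psi_k(\psi_t)\ge-C\big(1+k\sup_X|c_t|\big),
\]
where $C$ depends on the path only through the family and bounds for the
derivatives of $\psi_t$ in $t$ and $x$.
\end{lemma}

\begin{proof}
The assertion is local in $t$, so it suffices to prove it in a neighborhood of
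$t=0$, which may depend on $k$. Let $\xi$ be the vector field of type $(1,0)$ with
components
\[
\xi^a=-\frac12\sum_b\psi_0^{a\bar b}\,\frac{\partial\dot\psi_0}{\partial\bar z_b},
\]
and put $\gamma_\zeta(x)=\operatorname{ex}_x(\zeta\xi(x))$ for small
$\zeta\in\Cbb$. Each $\gamma_\zeta$ is a diffeomorphism of $X$, and
$\zeta\mapsto\gamma_\zeta(x)$ is holomorphic. Write
$\gamma_\zeta^*dV=e^{g(x,\zeta)}dV$. The function $g$ is smooth, with bounded
derivatives.

In a holomorphic frame near $x$, let
$h(x,\zeta)=\psi_{\Re\zeta}(\gamma_\zeta(x))$. Then
$\partial_\zeta\partial_{\bar\zeta}h$ does not depend on the frame, and is a
smooth function of $(x,\zeta)$. At $\zeta=0$ it is the Levi form of
$(z,\zeta)\mapsto\psi_{\Re\zeta}(z)$ on the vector $(\xi,1)$, namely
\[
\frac14|\partial\dot\psi_0|^2_{\psi_0}-\frac12|\partial\dot\psi_0|^2_{\psi_0}+\frac14\ddot\psi_0=\frac14c_0.
\]
Hence $k\,\partial_\zeta\partial_{\bar\zeta}h\le\frac k4\sup|c_0|+C$ for
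$|\zeta|<1/k$.

For $x\in X^N$ define
\[
U(x,\zeta)=\log\big|D(\gamma_\zeta(x_1),\dots,\gamma_\zeta(x_N))\big|^2_{\psi_{\Re\zeta}}
+\frac1p\sum_{j=1}^Ng(x_j,\zeta).
\]
In local frames the first term is $\log|F(\zeta)|^2-k\sum_jh(x_j,\zeta)$, with $F$
holomorphic. So if $B=\frac k4\sup|c_0|+C$ with $C$ large enough, then
$U(x,\zeta)+NB|\zeta|^2$ is subharmonic (or identically $-\infty$) in the disc
$|\zeta|<1/k$, for every $x$. Integrals and continuous suprema of logarithmically
subharmonic functions are logarithmically subharmonic. Therefore
\[
\frac1N\log\big\|e^{U(\cdot,\zeta)}\big\|_{L^p(dV^N)}+B|\zeta|^2
\]
is subharmonic in this disc. By the change of variables $y_j=\gamma_\zeta(x_j)$,
its first term is equal to $(\Psi_k-k\Ecal)(\psi_{\Re\zeta})$, which depends on
$\Re\zeta$ only. We conclude that
\[
\frac{d^2}{dt^2}(\Psi_k-k\Ecal)(\psi_t)\ge-4B,\qquad|t|<1/k.
\]
The lemma follows from \eqref{eq_E2}, because $|c_t-c_0|\lesssim1/k$ on this
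interval.
\end{proof}

\subsection{}
A geodesic with a prescribed smooth initial velocity need not exist. However, the
power saving in Proposition~\ref{prop_expansion} allows us to use a Taylor
polynomial instead. We write $\Ebb_\psi$ for the expectation in the
$\beta$-ensemble with the metric $\psi$ and the volume form $dV$.

\begin{proposition}\label{prop_mean}
Let $\psi$ range in a bounded family and $f$ in a bounded subset of
$C^\infty(X)$. If $\beta<\infty$ then
\[
\Ebb_\psi\,\frac1N\sum_{j=1}^Nf(x_j)=\int_X f\,d\nu_\psi+\frac1k\,m_\psi(f)+O(k^{-1-\kappa}).
\]
If $\beta=\infty$ the same formula holds, without the expectation, for every
Fekete configuration of $\psi$.
\end{proposition}

\begin{proof}
Fix an integer $l\ge1/\kappa$ and consider a path
\[
\psi_t=\psi+tf+t^2f_2+\dots+t^{l+1}f_{l+1}.
\]
The coefficient of $t^{i-2}$ in the Taylor series of $c_t$ is $i(i-1)f_i$ plus an
expression in $\psi,f,f_2,\dots,f_{i-1}$ and their derivatives. So we can choose
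smooth functions $f_2,\dots,f_{l+1}$ successively in such a way that
$c_t=O(|t|^l)$. They stay in a bounded subset of $C^\infty(X)$, and for small $t$
the metrics $\psi_t$ form a bounded family.

Put $\eps=k^{-\kappa}$ and $u(t)=\Psi_k(\psi_t)-\Psi(\psi_t)$. Since
$k\eps^l\le1$, Lemma~\ref{lem_convex} shows that $u(t)+Ct^2$ is convex on
$[-\eps,\eps]$. By Proposition~\ref{prop_expansion},
$u(\pm\eps)-u(0)=O(\eps^2)$. Hence both one-sided derivatives of $u$ at $0$ are
$O(\eps)$. In other words, both one-sided derivatives of $\Psi_k(\psi_t)$ at $0$
are
\begin{equation}\label{eq_deriv}
-m_\psi(f)+O(k^{-\kappa}).
\end{equation}

If $\beta<\infty$ then $\Psi_k(\psi_t)$ is differentiable, and its derivative at
$0$ is
\[
-k\Big(\Ebb_\psi\,\frac1N\sum_jf(x_j)-\int_X f\,d\nu_\psi\Big).
\]
If $\beta=\infty$ and $x$ is a Fekete configuration of $\psi$, then the smooth
function $N^{-1}\log|D(x)|^2_{\psi_t}+k\Ecal(\psi_t)$ lies below $\Psi_k(\psi_t)$
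and touches it at $t=0$. Its derivative at $0$, which is
$-k\big(N^{-1}\sum f(x_j)-\int f\,d\nu_\psi\big)$, therefore lies between the two
one-sided derivatives. In both cases we conclude by \eqref{eq_deriv}.
\end{proof}

Taking $\beta=\infty$ and $\psi=\phi$, we obtain Theorem~\ref{thm_main} with
$\kappa=1/(48n+88)$. We have made no attempt to optimize this exponent.

\section{Discrepancy of Fekete points}\label{sec_fekete}

We now pass to test functions of limited smoothness. We refine the argument of
\cite{LO16}, which has its origin in \cite{NO12}, by using the fact that each
Lagrange section has a critical point at its own node. In this section
$\psi=\phi$.

\subsection{}
Let $\Fcal_k=\{x_1,\dots,x_N\}$. We recall two facts from \cite[Section~3]{LO16}.
The points are separated, $d(x_i,x_j)\gtrsim k^{-1/2}$ for $i\ne j$. And there is
a basis of \emph{Lagrange sections} $\ell_j\in\HoLk$ with
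\[
|\ell_j(x_i)|=\delta_{ij},\qquad\sup_X|\ell_j|=1.
\]
Let $\Phi_j\in\HoLk$ represent the functional
$s\mapsto\langle s(x_j),\ell_j(x_j)\rangle$, so that
$|\Phi_j(y)|=|\Pi(y,x_j)|$. Put $\rho_j(y)=\langle\ell_j(y),\Phi_j(y)\rangle$.
The bases $(\ell_j)$ and $(\Phi_j)$ are biorthogonal, hence
\begin{equation}\label{eq_rho}
\int_X\rho_j\,d\nu=1,\qquad\sum_j\rho_j(y)=|\Pi(y,y)|,\qquad|\rho_j(y)|\le|\Pi(y,x_j)|.
\end{equation}
For a small constant $c_1>0$ define
\[
M_j(f)=\sup_{y\in X}\,e^{-c_1\sqrt k\,d(y,x_j)}\big(|f|+|\nabla f|+|\nabla^2f|\big)(y).
\]

\begin{lemma}\label{lem_lagrange}
If $c_1$ is small enough then, for every $f\in C^2(X)$,
\[
\Big|\int_X f\,d\mu_k-\int_X f\,d\nu\Big|\lesssim\frac1k\Big(\|f\|_{L^1(\nu)}+\frac1N\sum_{j=1}^NM_j(f)\Big).
\]
\end{lemma}

\begin{proof}
By \eqref{eq_rho},
\[
\int_X f(y)\,|\Pi(y,y)|\,d\nu-\sum_jf(x_j)=\sum_j\int_X\big(f-f(x_j)\big)\rho_j\,d\nu.
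\]
In view of \eqref{eq_diag}, it is enough to show that the $j$-th term on the
right is $O(M_j(f)/k)$.

Take normalized coordinates at $x_j$, and let $W=\{|z|<k^{-2/5}\}$. By
\eqref{eq_off}, the integral outside $W$ is $O(M_j(f)/k)$. On $W$ we replace
$f-f(x_j)$ by the linear term of its Taylor expansion. The remainder is
$\lesssim|z|^2e^{Cc_1\sqrt k|z|}M_j(f)$, so by \eqref{eq_off} it also contributes
$O(M_j(f)/k)$. It remains to prove that
\begin{equation}\label{eq_moments}
\int_Wz_a\,\rho_j\,d\nu=O(1/k),\qquad\int_W\bar z_a\,\rho_j\,d\nu=O(1/k).
\end{equation}

Let $F$ represent $\ell_j$. After multiplying the frame by a unimodular constant
we have $F(0)=1$, and then $\Phi_j$ is represented by $\Pi(z,0)$. The function
$|F|^2e^{-k\phi}$ is at most $1$ and equals $1$ at the origin, where $d\phi=0$.
Therefore $dF(0)=0$. By \eqref{eq_near}, on $W$ we have
\[
\rho_j\,d\nu=vNF(z)e^{-k|z|^2}\,dz
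+O\Big(Ne^{-k|z|^2/2}\big(k|z|^3+|z|+k^{-1/2}\big)+k^{-1}\Big)\,dz.
\]
The error term, multiplied by $|z|$, has integral $O(1/k)$. By rotational
symmetry, the integral of the main term against $z_a$ vanishes, and its integral
against $\bar z_a$ is a multiple of $\partial F/\partial z_a(0)=0$. This proves
\eqref{eq_moments}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_C2}]
The upper bound follows from Lemma~\ref{lem_lagrange}, since
$M_j(f)\lesssim\|f\|_{C^2}$. Together with Theorem~\ref{thm_main} and the density
of $C^\infty(X)$ in $C^2(X)$, it gives the last assertion.

For the lower bound, choose $2N$ disjoint balls of radius $\asymp k^{-1/2}$. At
least $N$ of them contain no point of $\Fcal_k$. Let $f$ be the sum of nonnegative
bump functions of height $1/k$ adapted to these empty balls. Then
$\|f\|_{C^2}\lesssim1$ and $\int f\,d\mu_k=0$, while $\int f\,d\nu\gtrsim1/k$.
\end{proof}

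\subsection{}
To prove Theorem~\ref{thm_balls} we first estimate $\mu_k-\nu$ in Sobolev norms.

\begin{lemma}\label{lem_sobolev}
Let $s=n+\frac12$. If $n\ge2$ then $k(\mu_k-\nu)\to\frac12(S-\bar S)\nu$ in the
norm of $H^{-s}(X)$. If $n=1$ then $\|\mu_k-\nu\|_{H^{-s}}\lesssim k^{-3/4}$.
\end{lemma}

\begin{proof}
Let $\lambda\ge1$, and let $u$ be a linear combination of eigenfunctions of
$-\Delta$ with eigenvalues at most $\lambda^2$. Then
$\|u\|_{H^i}\lesssim\lambda^i\|u\|_2$ for every $i\ge0$. We claim that
\begin{equation}\label{eq_band}
\Big|\int_X u\,d(\mu_k-\nu)\Big|\lesssim
\begin{cases}
k^{-1}\lambda^2\,\|u\|_2,&\lambda\le\sqrt k,\\[2pt]
(\lambda/\sqrt k)^n\,\|u\|_2,&\lambda>\sqrt k.
\end{cases}
\end{equation}
We use the Sobolev inequality on small balls, valid for smooth functions and
tensors $g$:
\begin{equation}\label{eq_sob}
|g(y)|^2\lesssim\eps^{-2n}\sum_{i=0}^{n+1}\eps^{2i}\int_{B(y,\eps)}|\nabla^ig|^2\,d\nu.
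\end{equation}
With $\eps=k^{-1/2}$ it gives
\[
M_j(u)^2\lesssim k^n\int_X e^{-2c_1\sqrt k\,d(y,x_j)}
\sum_{i=0}^{n+1}\sum_{l=0}^2k^{-i}|\nabla^{i+l}u|^2\,d\nu(y).
\]
By separation, $\sum_je^{-2c_1\sqrt k\,d(y,x_j)}\lesssim1$. So for
$\lambda\le\sqrt k$ we get $N^{-1}\sum M_j(u)^2\lesssim\lambda^4\|u\|_2^2$, and the
first case of \eqref{eq_band} follows from Lemma~\ref{lem_lagrange}. If
$\lambda>\sqrt k$, the balls $B(x_j,c/\lambda)$ are disjoint. Then \eqref{eq_sob}
gives $\sum|u(x_j)|^2\lesssim\lambda^{2n}\|u\|_2^2$, and the second case follows
by the Cauchy--Schwarz inequality.

Now let $\|f\|_{H^s}\le1$, and decompose $f=\sum u_\lambda$ into dyadic spectral
pieces, $\lambda=1,2,4,\dots$, with $\|u_\lambda\|_2\lesssim\lambda^{-s}$. The
series converges uniformly since $s>n$. By \eqref{eq_band}, the pieces with
$\lambda>\sqrt k$ contribute $O(k^{-s/2})$ to $\int f\,d(\mu_k-\nu)$. If $n=1$,
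the remaining pieces contribute
\[
\lesssim k^{-1}\sum_{\lambda\le\sqrt k}\lambda^{1/2}\lesssim k^{-3/4}.
\]
If $n\ge2$ then $s>2$. Fix a large $\Lambda$. The pieces with $\lambda>\Lambda$
contribute $O(\Lambda^{2-s}+k^{1-s/2})$ to the integral of $f$ against
$k(\mu_k-\nu)-\frac12(S-\bar S)\nu$. The pieces with $\lambda\le\Lambda$ lie in a
fixed finite dimensional space of smooth functions, so by Theorem~\ref{thm_main}
their contribution tends to zero uniformly in $f$. We let $k\to\infty$ and then
$\Lambda\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_balls}]
Let $Tu(y)=\int_{B(y,r)}u\,d\nu$. As $r$ is smaller than the injectivity radius,
the kernel of $T$ is, modulo a smooth function, an oscillatory integral with phase
$\theta(r-d(x,y))$ and a symbol of order $-1$ in $\theta\in\mathbb R$. Thus $T$ is
a Fourier integral operator of order $-(2n+1)/2$, associated with the graphs of
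the geodesic flow at times $\pm r$. It therefore maps $L^2(X)$ boundedly into
$H^s(X)$, $s=n+\frac12$, see \cite[Section~25.3]{Hor85}. For a signed measure
$\omega$ on $X$ and $u\in L^2(X)$, Fubini's theorem gives
\[
\Big|\int_X u(x)\,\omega(B(x,r))\,d\nu(x)\Big|=\Big|\int_X Tu\,d\omega\Big|
\lesssim\|u\|_2\,\|\omega\|_{H^{-s}}.
\]
Hence $\|\omega(B(\cdot,r))\|_2\lesssim\|\omega\|_{H^{-s}}$, and the theorem
follows from Lemma~\ref{lem_sobolev}.
\end{proof}

\section{Fluctuations of $\beta$-ensembles}\label{sec_fluct}

In this section $\beta<\infty$. For a smooth real function $g$ we denote by
$\Ebb^g$ and $\Var^g$ the expectation and the variance in the $\beta$-ensemble
with the metric $\phi$ and the volume form $e^gdV$. We abbreviate
$\Sigma f=\sum_jf(x_j)$. All estimates are uniform for $f$ and $g$ in bounded
subsets of $C^\infty(X)$.

\subsection{}
The same ensemble is obtained from the volume form $dV$ and the metric
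\[
\psi=\phi-\frac g{pk}.
\]
For this metric,
\[
\int_X f\,d\nu_\psi=\int_X f\,d\nu-\frac1{pk}\int_X f\Delta g\,d\nu+O(k^{-2}),
\qquad m_\psi(f)=m(f)+O(k^{-1}).
\]
So Proposition~\ref{prop_mean} yields
\begin{equation}\label{eq_tilt}
\frac kN\,\Ebb^g\,\Sigma f=k\int_X f\,d\nu+m(f)-\frac2\beta\int_X f\Delta g\,d\nu+O(k^{-\kappa}).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm_szego}]
We have $\frac d{dt}\log\Ebb\,e^{t\Sigma f}=\Ebb^{tf}\Sigma f$ and
$-\frac2\beta\int f\Delta f\,d\nu=\sigma^2(f)$. Apply \eqref{eq_tilt} with $g=tf$
and integrate over $0\le t\le1$.
\end{proof}

\subsection{}
Define the normalized variance
\[
V_k(g,f)=\frac kN\Var^g(\Sigma f)=\frac d{dt}\Big|_{t=0}\frac kN\,\Ebb^{g+tf}\,\Sigma f.
\]
By \eqref{eq_tilt}, its average along a segment in the direction $f$ is close to
$\sigma^2(f)$. The convexity of Section~\ref{sec_convex} shows that it can never
be much smaller than $\sigma^2(f)$. It is therefore close to $\sigma^2(f)$ on most
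of the segment.

\begin{lemma}\label{lem_var}
We have $V_k(g,f)\ge\sigma^2(f)-C/k$. Consequently, for each fixed $T>0$,
\begin{equation}\label{eq_L1}
\int_{-T}^T\big|V_k(g+tf,f)-\sigma^2(f)\big|\,dt\lesssim k^{-\kappa}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi=\phi-g/(pk)$ and $h=|\partial f|^2_\psi$, and consider the path
$\psi_t=\psi+tf+\frac12t^2h$. It satisfies $c_0=0$. Since $\beta<\infty$, the
function $\Psi_k(\psi_t)$ is smooth, and by Lemma~\ref{lem_convex} its second
derivative at $0$ is at least $-C$. The term $k\Ecal$ does not contribute to this
derivative, by \eqref{eq_E2}. Differentiating under the integral sign, we find
\[
\frac{pk^2}N\Var^g(\Sigma f)-\frac kN\,\Ebb^g\,\Sigma h\ge-C.
\]
By \eqref{eq_tilt},
$N^{-1}\Ebb^g\Sigma h=\int|\partial f|^2\,d\nu+O(1/k)$. Dividing by $pk$ gives
the first assertion.

Next, \eqref{eq_tilt} at the endpoints $g\pm Tf$ shows that
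\[
\int_{-T}^T\big(V_k(g+tf,f)-\sigma^2(f)\big)\,dt=O(k^{-\kappa}).
\]
The integrand is bounded below by $-C/k$, and \eqref{eq_L1} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_clt}]
Put $g_a=\sum a_if_i$. These functions form a bounded subset of $C^\infty(X)$.
Let $f=\sum_{i\le r}b_if_i$ with $b\ne0$, and let $\eps=\sqrt{k/N}$, so that
$\eps\lesssim1$. Taylor's formula for $t\mapsto\log\Ebb^{g_a}e^{t\Sigma f}$ gives
\[
\log\Ebb^{g_a}e^{Y_k(f)}=\int_0^1(1-u)\,V_k(g_a+u\eps f,f)\,du.
\]
Denote by $e_k(a,f)$ the absolute value of the difference between this quantity
and $\sigma^2(f)/2$. Fix the coordinates $a_i$ with $i>r$, and integrate over the
first $r$ coordinates along lines parallel to $b$. By \eqref{eq_L1} and Fubini's
theorem,
\begin{equation}\label{eq_ek}
\int e_k(a,f)\,da\le C_f\,k^{-\kappa},
\end{equation}
where $da$ is the uniform probability measure on $[-1,1]^\Nbb$. After enlarging
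$C_f$, this holds for all $k\ge k_0$, with $k_0$ independent of $f$.

Let $h_1,h_2,\dots$ enumerate the nontrivial finite rational combinations of the
$f_i$, and set
\[
e_k(a)=\sum_l2^{-l}C_{h_l}^{-1}\,e_k(a,h_l),\qquad
K(a)=\{k\ge k_0:e_k(a)\le k^{-\kappa/2}\}.
\]
By \eqref{eq_ek} and Markov's inequality, the set of $a$ with $k\notin K(a)$ has
measure at most $k^{-\kappa/2}$ when $k\ge k_0$. Hence
$\sum_{k\notin K(a)}1/k<\infty$ for almost every $a$, and then $K(a)$ has density
one.

Fix such an $a$, and let $k\to\infty$ in $K(a)$. The convex functions
$f\mapsto\log\Ebb^{g_a}e^{Y_k(f)}$ converge to $\sigma^2(f)/2$ at every $h_l$.
For each $r$ this is a dense subset of the span of $f_1,\dots,f_r$, so they
converge on the whole span. Thus the Laplace transform of $Y_k(f)$ converges to
that of a centered Gaussian variable with variance $\sigma^2(f)$, which proves the
theorem.
\end{proof}

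\end{document}
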